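\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[The sharp constant in Mori's theorem]{The sharp constant in Mori's theorem on quasiconformal mappings of the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C62; Secondary 30C75, 33E05}

\begin{abstract}
Mori proved in 1956 that a $K$-quasiconformal self-mapping of the unit
disk which fixes the origin is H\"older continuous with exponent $1/K$
and constant $16$. We show that the best constant for each $K$ is
$16^{1-1/K}$. This statement is known as Mori's conjecture. The proof
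bounds the rate of change of a chord along a quasiconformal flow by an
area, and then bounds the area in terms of the chord. As an application
we find the exact H\"older constant for quasiconformal parametrizations
of a disk-type minimal surface.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

Let $\mathbf U=\{z:|z|<1\}$ be the unit disk of the complex plane
$\mathbf C$ and let $\mathbf T$ be the unit circle. We write $dA$ for
the area measure and $\partial$, $\bar\partial$ for the complex
derivatives. For a function $\varphi$ integrable in $\mathbf U$ we put
$$\|\varphi\|=\frac1{2\pi}\iint_{\mathbf U}|\varphi|\,dA .$$
Thus $2\pi\|\varphi\|$ is the area of $\mathbf U$ in the metric
$|\varphi(\zeta)||d\zeta|^2$.

\subsection{Quasiconformal mappings}
A sense-preserving homeomorphism $f$ between plane domains is
\emph{$K$-quasiconformal}, $K\ge1$, if $f\in W^{1,2}_{\rm loc}$ and
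$$\bar\partial f=\mu\,\partial f\quad\text{a.e.},\qquad
\|\mu\|_\infty\le\kappa:=\frac{K-1}{K+1}.$$
The function $\mu$ is the \emph{complex dilatation} of $f$. We denote by
$\mathcal Q_K$ the class of $K$-quasiconformal mappings of $\mathbf U$
onto itself with $f(0)=0$. They extend to homeomorphisms of
$\overline{\mathbf U}$. \emph{Mori's constant} is
$$M(K)=\sup\left\{\frac{|f(z)-f(w)|}{|z-w|^{1/K}}:\
f\in\mathcal Q_K,\ z,w\in\mathbf U,\ z\ne w\right\}.$$

\subsection{Parametric representation}\label{param}
We use the following theorem of Ahlfors and Bers (\cite{AB}, see also
\cite[Chapter~V]{Ahl}). Let $\mu\in L^\infty(\mathbf C)$ and
$\|\mu\|_\infty\le\kappa<1$. For $0\le t\le1$ there is a unique
quasiconformal mapping $f_t$ of $\mathbf C$ onto itself which fixes $0$
and $1$ and has dilatation $t\mu$. For every $z$ the function
$t\mapsto f_t(z)$ is continuously differentiable, and
$\frac{d}{dt}f_t(z)=V_t(f_t(z))$, where
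\begin{equation}\label{field}
V_t(w)=-\frac1\pi\iint_{\mathbf C}\nu_t(\zeta)
\left(\frac1{\zeta-w}-\frac{w}{\zeta-1}+\frac{w-1}{\zeta}\right)dA(\zeta)
\end{equation}
and
\begin{equation}\label{nu}
\nu_t\circ f_t=\frac{\mu}{1-t^2|\mu|^2}\,
\frac{\partial f_t}{\overline{\partial f_t}},
\qquad\text{so that}\quad
\|\nu_t\|_\infty\le\frac{\kappa}{1-t^2\kappa^2}.
\end{equation}
In particular $\bar\partial V_t=\nu_t$ in the sense of distributions.

We call $\mu$ \emph{symmetric} if
$\mu(1/\bar z)=(z/\bar z)^2\,\overline{\mu(z)}$ a.e. In this case
uniqueness gives $f_t(1/\bar z)=1/\overline{f_t(z)}$, and therefore
$f_t(\mathbf U)=\mathbf U$. Differentiating in $t$ we get
$V_t(w)=-w^2\,\overline{V_t(1/\bar w)}$. Applying $\bar\partial$ we see
that $\nu_t$ is symmetric too.

\subsection{Background and statement of the main result}
Ahlfors \cite{Ahl54} proved that $M(K)$ is finite. Mori \cite{Mori}
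showed that $M(K)\le16$, and that no smaller number serves for all $K$.
Since $M(1)=1$, this leaves the question of the best constant for a
given $K$. It is known that $M(K)\ge16^{1-1/K}$, and \emph{Mori's
conjecture} asserts that equality holds; see \cite[p.~68]{LV},
\cite{AVV} and \cite{BV}.

Upper bounds for $M(K)$ and for its analogue in space were obtained by
Anderson and Vamanamurthy \cite{AV}, by Fehlmann and Vuorinen \cite{FV},
whose bound tends to $1$ as $K\to1$, and by Bhayo and Vuorinen
\cite{BV}. The best bound of the conjectured form known to us is
$M(K)\le46^{1-1/K}$, due to Qiu \cite{Qiu} (see the account in
\cite{BV}).

Sharp results are known for several related problems. If $w=0$, then
$|f(z)|\le4^{1-1/K}|z|^{1/K}$ by a theorem of Wang \cite{Wang}; see also
H\"ubner \cite{Hub}. The case $z,w\in\mathbf T$ is governed by the
theorem of Agard and Gehring \cite{AG} on the distortion of angles.
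After reflection in $\mathbf T$, both are problems about four points of
the sphere. For mappings which are the identity on $\mathbf T$, Prause
\cite{Pr} found the sharp H\"older constant $4^{1-1/K}$. The general
problem involves the six points $0,\infty,z,w,1/\bar z,1/\bar w$, and to
our knowledge it has remained open.

We prove the conjecture.

\begin{theorem}\label{thm}
Let $f$ be a $K$-quasiconformal mapping of the unit disk onto itself
with $f(0)=0$. Then for all $z,w\in\overline{\mathbf U}$
\begin{equation}\label{mori}
16^{1-K}|z-w|^{K}\le|f(z)-f(w)|\le16^{1-1/K}|z-w|^{1/K}.
\end{equation}
Both constants are best possible for every $K\ge1$. In particular
$$M(K)=16^{1-1/K}.$$
\end{theorem}

Section~2 contains the preparatory lemmas, and Theorem~\ref{thm} is
proved in Section~3. The decisive step is the area estimate of
Lemma~\ref{key}.

The plan of the proof resembles that of Kalaj's paper \cite{Ka} on
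quasiconformal harmonic surfaces. There a derivative is estimated by the
integral of an explicit kernel, and the kernel is bounded by chords of
the mapping, so that the unknown quantity occurs on both sides. In the
Mori-type lemma of \cite{Ka} the estimate is closed by an upper bound
for an area, and the resulting differential inequality is integrated to
a H\"older condition. That lemma differentiates with respect to a radius
and uses the isoperimetric inequality, and its exponent and constant are
not sharp. We differentiate with respect to the dilatation instead. The
area which then appears is that of a quadratic differential with six
poles, and Lemma~\ref{key} takes the place of the isoperimetric
inequality.

Differentiation with respect to the dilatation is the parametric method
of Shah \cite{Shah} (see \cite{LK}), by which the case $w=0$ was
treated. The integral $I$ below occurs in Agard's formula \cite{Ag} for
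the hyperbolic metric of the twice punctured plane, and we estimate it
by the classical Gauss--Landen iteration (see \cite{Cox}). The new point
is that the differential with six poles can be split in two ways into
differentials with four poles (Lemma~\ref{split}), and that for each
pair of points one of the two splittings gives the constant $16$.

Corollary~\ref{surf} transfers the result to minimal surfaces and to
self-mappings of the disk which move the origin.

\section{Auxiliary results}

For distinct points $a,b\in\mathbf U\setminus\{0\}$ we put
$$P(\zeta)=(\zeta-a)(\zeta-b),\qquad
Q(\zeta)=(1-\bar a\zeta)(1-\bar b\zeta)$$
and
\begin{equation}\label{phi}
\varphi_{a,b}(\zeta)=\frac1{P}+\frac1{\zeta^2Q}-\frac1{\zeta^2}
=\frac1P+\frac{\bar a+\bar b-\bar a\bar b\zeta}{\zeta Q}.
\end{equation}
All poles of $\varphi_{a,b}$ are simple, so $\|\varphi_{a,b}\|<\infty$.

\begin{lemma}\label{chord}
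Let $\mu$ be symmetric and let $f_t$ and $\nu_t$ be as in
Subsection~\ref{param}. Let $z,w\in\mathbf U\setminus\{0\}$ be distinct,
and put $a=f_t(z)$, $b=f_t(w)$. Then
$$\frac{d}{dt}\log|f_t(z)-f_t(w)|
=-\frac1\pi\re\iint_{\mathbf U}\nu_t\,\varphi_{a,b}\,dA .$$
\end{lemma}

\begin{proof}
By \eqref{field} the left side equals
$$\re\frac{V_t(a)-V_t(b)}{a-b}
=-\frac1\pi\re\iint_{\mathbf C}\nu_t\psi\,dA,\qquad
\psi(\zeta)=\frac1{P(\zeta)}+\frac1{\zeta(1-\zeta)}.$$
In the integral over $|\zeta|>1$ we replace $\zeta$ by $1/\bar\zeta$ and
conjugate the integrand. As $\nu_t$ is symmetric, this gives
$$\re\iint_{|\zeta|>1}\nu_t\psi\,dA=\re\iint_{\mathbf U}\nu_t\psi^*\,dA,$$
where
$$\psi^*(\zeta)=\zeta^{-4}\,\overline{\psi(1/\bar\zeta)}
=\frac1{\zeta^2Q(\zeta)}-\frac1{\zeta^2(1-\zeta)}.$$
Finally, $\psi+\psi^*=\varphi_{a,b}$.
\end{proof}

\begin{definition}
Let $z_1,z_2,z_3$ be distinct points of $\mathbf C$, possibly collinear,
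and let $r,s,d$ be their mutual distances. We put
$$I(r,s,d)=\frac1{2\pi}\iint_{\mathbf C}
\frac{dA(\zeta)}{|\zeta-z_1||\zeta-z_2||\zeta-z_3|}.$$
For $0<\rho<1$ we put $\rho'=\sqrt{1-\rho^2}$ and
$$J(\rho)=\tfrac12\,I(1,\rho^2,1-\rho^2).$$
\end{definition}

The integral is finite and invariant under isometries of the plane.
Hence $I$ is a well-defined symmetric function of $r,s,d$. It is
homogeneous of degree $-1$. By symmetry, $J(\rho)=J(\rho')$.

\begin{lemma}\label{four}
Let $z_1,\dots,z_4$ be distinct and let $d_{jk}=|z_j-z_k|$. Then
\begin{equation}\label{fourpt}
\frac1{2\pi}\iint_{\mathbf C}\frac{dA(\zeta)}{\prod_{j=1}^4|\zeta-z_j|}
=I(d_{12}d_{34},\,d_{13}d_{24},\,d_{14}d_{23}).
\end{equation}
Moreover, if $A,B\in\mathbf C\setminus\{0\}$ and $A^2\ne B^2$, then
\begin{equation}\label{landen}
I(|A|^2,|B|^2,|A^2-B^2|)
=\frac12\,I\left(\frac{|A+B|^2}4,\,|AB|,\,\frac{|A-B|^2}4\right).
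\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=1/(\zeta-z_4)$ and $\xi_j=1/(z_j-z_4)$, $j=1,2,3$. The left
side of \eqref{fourpt} becomes
$$|\xi_1\xi_2\xi_3|\;I(|\xi_1-\xi_2|,|\xi_1-\xi_3|,|\xi_2-\xi_3|).$$
We have $|\xi_1-\xi_2|/|\xi_1\xi_2\xi_3|=d_{12}d_{34}$, and similarly
for the other two pairs. So \eqref{fourpt} follows by homogeneity.

The left side of \eqref{landen} corresponds to the points $0,A^2,B^2$.
The substitution $\zeta=\xi^2$, followed by \eqref{fourpt}, turns it into
$$\frac2{2\pi}\iint_{\mathbf C}\frac{dA(\xi)}{|\xi^2-A^2||\xi^2-B^2|}
=2\,I(4|AB|,|A-B|^2,|A+B|^2).$$
By homogeneity this is the right side of \eqref{landen}.
\end{proof}

The constant $16$ comes from the next lemma.

\begin{lemma}\label{triangle}
Let $a,b\in\mathbf C\setminus\{0\}$ be distinct, let $r=|a|$, $s=|b|$,
$d=|a-b|$, and let $2\alpha\in[0,\pi]$ be the angle between the vectors
$a$ and $b$. Then
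\begin{equation}\label{Ibound}
I(r,s,d)\le\frac{1}{\sqrt{rs}\,\cos(\alpha/2)}\,\log\frac{8(r+s)}{d}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $a=re^{i\alpha}$ and $b=se^{-i\alpha}$. Define
$$A_0=\sqrt r\,e^{i\alpha/2},\quad B_0=\sqrt s\,e^{-i\alpha/2},\quad
A_{n+1}=\frac{A_n+B_n}2,\quad B_{n+1}=\sqrt{A_nB_n},$$
with the principal square root. All these numbers are nonzero and lie in
the sector $|\arg z|\le\pi/4$. Hence $|A_n-B_n|\le|A_n+B_n|$. Put
$d_n=|A_n^2-B_n^2|$. Then $d_0=d$ and
\begin{equation}\label{dn}
0<d_{n+1}=\frac{|A_n-B_n|^2}4=\frac{d_n^2}{16|A_{n+1}|^2},
\qquad d_{n+1}\le\frac{d_n}4 .
\end{equation}
Since $|A_{n+1}-A_n|=\frac12|A_n-B_n|=\sqrt{d_{n+1}}$, the sequences
$A_n$ and $B_n$ converge to a common limit $m$.

The inequality $\cos^2\frac{x+y}2\ge\cos x\cos y$ shows that
$(\re B_{n+1})^2\ge\re A_n\re B_n$. We also have
$(\re A_{n+1})^2\ge\re A_n\re B_n$. So the product $\re A_n\re B_n$ is
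nondecreasing, and
\begin{equation}\label{limit}
|m|^2\ge\re A_1\re B_1
=\frac{\sqrt r+\sqrt s}2\,(rs)^{1/4}\cos\frac\alpha2
\ge\sqrt{rs}\,\cos\frac\alpha2 .
\end{equation}

Put $C=8(r+s)$. The sequence $\max\{|A_n|^2,|B_n|^2\}$ is nonincreasing,
and for $n=1$ it is at most $(r+s)/2$. Thus $16|A_{n+1}|^2\le C$ for
$n\ge0$, and \eqref{dn} gives $C/d_{n+1}\le(C/d_n)^2$. Therefore
\begin{equation}\label{double}
\log\frac C{d_n}\le2^n\log\frac Cd .
\end{equation}

By \eqref{landen}, $I(r,s,d)=2^{-n}I_n$, where
$$I_n=\frac1{2\pi}\iint_{\mathbf C}
\frac{dA(\zeta)}{|\zeta||\zeta-A_n^2||\zeta-B_n^2|}.$$
Fix $0<\delta<|m|^2/2$ and let $n\to\infty$. The contribution of the set
$|\zeta-A_n^2|\ge\delta$ to $I_n$ stays bounded. In the complementary
disk we have $|\zeta|\ge|m|^2-2\delta$ for large $n$, and
\[\begin{split}
\frac1{2\pi}\iint_{|\zeta-A_n^2|<\delta}
\frac{dA(\zeta)}{|\zeta-A_n^2||\zeta-B_n^2|}
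&=\frac1{2\pi}\iint_{|\xi|<\delta/d_n}\frac{dA(\xi)}{|\xi||\xi-1|}\\
&=\log\frac C{d_n}+O(1).
\end{split}\]
Together with \eqref{double} this yields
$$I(r,s,d)\le\frac{\log(C/d)}{|m|^2-2\delta}+O(2^{-n}).$$
Let $n\to\infty$, then let $\delta\to0$, and use \eqref{limit}.
\end{proof}

\begin{lemma}\label{Jlem}
For $0<\rho<1$ we have
\begin{equation}\label{J1}
J(\rho)\le\frac1\rho\log\frac4{\rho'}
\end{equation}
and
\begin{equation}\label{J2}
J(\rho)\le\log\frac8{\rho\rho'}.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{triangle} with $a=1$ and $b=\rho^2$ gives
$$2J(\rho)\le\frac1\rho\log\frac{8(1+\rho^2)}{1-\rho^2},$$
and \eqref{J1} follows.

Both sides of \eqref{J2} are symmetric in $\rho$ and $\rho'$, so we may
assume that $\rho^2\le1/2$. Then $1/\rho'\le1+\rho^2$, and \eqref{J1}
applied to $\rho'$ gives
$$J(\rho)=J(\rho')\le\log\frac4\rho+\rho^2\log\frac4\rho .$$
The function $\rho^2\log(4/\rho)-\rho^2/2$ increases on $(0,1)$. Its
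value at $\rho^2=1/2$ is $\frac54\log2-\frac14<\log2$. Since
$\rho^2/2\le\log(1/\rho')$, we get
$\rho^2\log(4/\rho)\le\log(2/\rho')$. This proves \eqref{J2}.
\end{proof}

From now on $a,b\in\mathbf U\setminus\{0\}$ are distinct, $r,s,d,\alpha$
are as in Lemma~\ref{triangle}, and
\begin{equation}\label{notation}
g=rs,\qquad \rho=\frac{d}{|1-a\bar b|},\qquad
\theta=\frac{(1-r^2)(1-s^2)}{1-g^2}.
\end{equation}
We will use the elementary identities
\begin{equation}\label{id1}
d^2=(r-s)^2+4g\sin^2\alpha,\qquad|1-a\bar b|^2=(1-g)^2+4g\sin^2\alpha,
\end{equation}
\begin{equation}\label{id2}
(1-r^2)(1-s^2)=(1-g)^2-(r-s)^2=(1+g)^2-(r+s)^2 .
\end{equation}
They imply
\begin{equation}\label{rhoprime}
1-\rho^2=\frac{(1-r^2)(1-s^2)}{|1-a\bar b|^2}.
\end{equation}
We also put
$$\varphi_a(\zeta)=\frac1{\zeta(\zeta-a)}+\frac{\bar a}{\zeta(1-\bar a\zeta)}
=\frac{1-r^2}{\zeta(\zeta-a)(1-\bar a\zeta)},$$
and define $\varphi_b$ in the same way.

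\begin{lemma}\label{norms}
We have
$$\left\|\frac1{\zeta P}\right\|+\left\|\frac1{\zeta Q}\right\|=I(r,s,d),$$
$$\|\varphi_a\|=(1-r^2)J(r),\qquad
\left\|\frac1{PQ}\right\|=\frac{J(\rho)}{|1-a\bar b|^2}.$$
\end{lemma}

\begin{proof}
The reflection $\zeta\mapsto1/\bar\zeta$ carries the measure
$dA/|\zeta Q|$ to $dA/|\zeta P|$. This gives the first formula. The
reflection preserves the measures $|\varphi_a|\,dA$ and $dA/|PQ|$, so
half of their mass lies in $\mathbf U$. Hence
$$\|\varphi_a\|=\frac{1-r^2}{2r}\,
I\left(\frac1r,\,r,\,\frac{1-r^2}r\right)=(1-r^2)J(r).$$
Likewise, \eqref{fourpt} for the points $a,b,1/\bar a,1/\bar b$ gives
$$\left\|\frac1{PQ}\right\|=\frac1{2g}\,
I\left(\frac{d^2}g,\,\frac{(1-r^2)(1-s^2)}g,\,\frac{|1-a\bar b|^2}g\right).$$
The last formula now follows from \eqref{rhoprime} and homogeneity.
\end{proof}

\begin{lemma}\label{split}
Let
$$c_1=\frac{sa+rb}{r+s},\qquad
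c_2=\frac{s^2(1-r^2)a+r^2(1-s^2)b}{1-g^2}.$$
Then
\begin{align}
\varphi_{a,b}&=\frac{c_1}{\zeta P}+\frac{\bar c_1}{\zeta Q}
+\frac{r\varphi_a+s\varphi_b}{r+s},\label{split1}\\
\varphi_{a,b}&=\frac{c_2}{\zeta P}+\frac{\bar c_2}{\zeta Q}
+\theta\,\frac{|1-a\bar b|^2}{PQ}.\label{split2}
\end{align}
Moreover
\begin{equation}\label{moduli}
|c_1|\le\sqrt g\cos\alpha,\qquad|c_2|^2=g^2(1-\theta W),
\quad\text{where}\quad W=\frac{|1-a\bar b|^2}{1-g^2}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{phi} we get directly
$$\varphi_{a,b}-\frac b{\zeta P}-\frac{\bar b}{\zeta Q}=\varphi_a,\qquad
\varphi_{a,b}-\frac a{\zeta P}-\frac{\bar a}{\zeta Q}=\varphi_b .$$
Adding these with the weights $r/(r+s)$ and $s/(r+s)$ gives
\eqref{split1}.

To prove \eqref{split2}, consider the polynomials
$$N_1=\zeta PQ\,\varphi_{a,b}=\zeta Q+(\bar a+\bar b-\bar a\bar b\zeta)P,
\qquad N_2=c_2Q+\bar c_2P .$$
Both have degree at most two. In each of them the coefficient of
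$\zeta^2$ is the conjugate of the constant term. The constant terms
agree, since
$$c_2+\bar c_2\,ab=s^2a+r^2b=(\bar a+\bar b)\,ab .$$
Hence $N_1-N_2=\lambda\zeta$ for some constant $\lambda$. At $\zeta=a$
this reads $\lambda a=(a-c_2)Q(a)$. Since
$$a-c_2=\frac{(1-s^2)\,a\,(1-\bar ab)}{1-g^2},\qquad
Q(a)=(1-r^2)(1-a\bar b),$$
we find $\lambda=\theta|1-a\bar b|^2$. Division by $\zeta PQ$ gives
\eqref{split2}.

Next, $|c_1|=2g\cos\alpha/(r+s)\le\sqrt g\cos\alpha$. For real $x,y$ we
have $|xa+yb|^2=(xr+ys)^2-4xyg\sin^2\alpha$. Therefore, by \eqref{id1}
and \eqref{id2},
\[\begin{split}
(1-g^2)^2|c_2|^2
&=g^2\left[(r+s)^2(1-g)^2-4g(1-r^2)(1-s^2)\sin^2\alpha\right]\\
&=g^2\left[(1-g^2)^2-(1-r^2)(1-s^2)|1-a\bar b|^2\right].
\end{split}\]
This proves \eqref{moduli}.
\end{proof}

\section{The main results}

We first bound the area in Lemma~\ref{chord} by a function of the chord
alone.

\begin{lemma}\label{key}
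For all distinct $a,b\in\mathbf U\setminus\{0\}$,
\begin{equation}\label{keyineq}
\frac1{2\pi}\iint_{\mathbf U}|\varphi_{a,b}|\,dA\le\log\frac{16}{|a-b|}.
\end{equation}
\end{lemma}

\begin{proof}
We keep the notation of Section~2 and put
$$k=\sin\frac\alpha2,\qquad k'=\cos\frac\alpha2,\qquad
L=\log\frac{16}d,\qquad L_1=\log\frac{8(r+s)}d .$$
Since $d\le r+s<2$, we have $1<L_1<L$. Lemma~\ref{triangle} says that
\begin{equation}\label{IL}
I(r,s,d)\le\frac{L_1}{k'\sqrt g}.
\end{equation}
We distinguish two cases, according to how close the points are to
$\mathbf T$ in comparison with the angle between them.

\smallskip
\emph{Case 1: $1-g<k^2$.} Here we use \eqref{split1}. Let
$\omega(x)=x\log(4/\sqrt x)$. By Lemma~\ref{norms} and \eqref{J1},
$$r\|\varphi_a\|\le\omega(1-r^2),\qquad s\|\varphi_b\|\le\omega(1-s^2).$$
With \eqref{moduli} and \eqref{IL} this gives
$$\|\varphi_{a,b}\|\le\frac{\cos\alpha}{k'}\,L
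+\frac{\omega(1-r^2)+\omega(1-s^2)}{r+s}.$$
The function $\omega$ is concave and increasing on $(0,1]$. Furthermore
$$1-\frac{r^2+s^2}2\le1-g<k^2,\qquad r+s\ge2\sqrt g>2k'.$$
Hence
$$\frac{\omega(1-r^2)+\omega(1-s^2)}{r+s}\le\frac{\omega(k^2)}{k'}
=\frac{k^2}{k'}\log\frac4k .$$
By \eqref{id2} we have $|r-s|\le1-g<k^2$, and so by \eqref{id1}
$$d^2\le k^4+16k^2(1-k^2)\le16k^2 .$$
Thus $\log(4/k)\le L$. Since $\cos\alpha=1-2k^2$, we conclude that
$$\|\varphi_{a,b}\|\le\frac{1-2k^2}{k'}\,L+\frac{k^2}{k'}\,L=k'L\le L .$$

\smallskip
\emph{Case 2: $1-g\ge k^2$, that is, $\sqrt g\le k'$.} Here we use
\eqref{split2}. By Lemma~\ref{norms}, \eqref{moduli} and \eqref{IL},
\begin{equation}\label{case2}
\|\varphi_{a,b}\|\le XL_1+\theta J(\rho),\qquad
X=\frac{\sqrt g}{k'}\sqrt{1-\theta W}.
\end{equation}
Put $h=(1-g)/(1+g)$. Then
\begin{equation}\label{gh}
g=\frac{1-h}{1+h},\qquad1-g^2=\frac{4h}{(1+h)^2},
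\end{equation}
and \eqref{id1} and \eqref{id2} give
\begin{equation}\label{hfacts}
0<\theta\le h<1,\qquad\frac{r+s}2\le\frac1{1+h},\qquad
W=h+\frac{1-h^2}h\sin^2\alpha .
\end{equation}
We claim that
\begin{equation}\label{claim}
XL_1\le(1-\theta)L_1-\theta\log\frac W2 .
\end{equation}

Suppose first that $W\ge2$. As $\sqrt g\le k'$, we have
$$X\le\sqrt{1-\theta W}\le1-\frac{\theta W}2
=1-\theta-\theta\left(\frac W2-1\right).$$
Now \eqref{claim} follows, because $L_1>1$ and $W/2-1\ge\log(W/2)\ge0$.

Suppose next that $W<2$. Then it is enough to show that $X\le1-\theta$.
For $0\le\alpha\le\pi/2$ we have $\tan(\alpha/2)\le\sin\alpha$. So by
\eqref{gh} and \eqref{hfacts},
$$\frac g{k'^2}=g\left(1+\tan^2\frac\alpha2\right)\le g(1+\sin^2\alpha)
=\frac{1+hW-2h^2}{(1+h)^2}.$$
Using the inequality between the geometric and the arithmetic mean, and
then $W<2$ and $\theta\le h$, we obtain
\[\begin{split}
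(1+h)X&\le\sqrt{(1+hW-2h^2)(1-\theta W)}\\
&\le1-h^2+(h-\theta)\frac W2\\
&\le1-h\theta+h-\theta=(1+h)(1-\theta).
\end{split}\]
This completes the proof of \eqref{claim}.

We turn to the second term in \eqref{case2}. By \eqref{notation},
\eqref{rhoprime} and \eqref{gh},
$$\frac8{\rho\rho'}=\frac{8\,|1-a\bar b|^2}{d\sqrt{\theta(1-g^2)}}
=\frac{16}d\cdot\frac W2\cdot\frac{2\sqrt{h/\theta}}{1+h}.$$
So \eqref{J2} yields
\begin{equation}\label{Jfinal}
J(\rho)\le L-\log(1+h)+\log\frac W2+\log\left(2\sqrt{h/\theta}\right).
\end{equation}
By \eqref{hfacts} we also have $L_1\le L-\log(1+h)$. When we insert
\eqref{claim} and \eqref{Jfinal} in \eqref{case2}, the terms with $W$
cancel, and we get
$$\|\varphi_{a,b}\|\le L-\log(1+h)+\theta\log\left(2\sqrt{h/\theta}\right).$$
Finally, the concavity of the logarithm gives
$$(1-\theta)\log1+\theta\log\left(2\sqrt{h/\theta}\right)
\le\log\left(1-\theta+2\sqrt{h\theta}\right)\le\log(1+h).$$
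Hence $\|\varphi_{a,b}\|\le L$ in this case as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
By continuity it suffices to prove \eqref{mori} for distinct
$z,w\in\mathbf U\setminus\{0\}$. Extend the dilatation of $f$ to a
symmetric function $\mu$ on $\mathbf C$, and let $f_t$ be as in
Subsection~\ref{param}, with $\kappa=(K-1)/(K+1)$. Then $f_0$ is the
identity. The mappings $f$ and $f_1$ have the same dilatation in
$\mathbf U$, map $\mathbf U$ onto itself and fix $0$. So they differ by
a rotation.

Consider the positive function
$$\Lambda(t)=\log\frac{16}{|f_t(z)-f_t(w)|},\qquad0\le t\le1 .$$
Lemma~\ref{chord}, \eqref{nu} and Lemma~\ref{key} give
$$|\Lambda'(t)|\le2\|\nu_t\|_\infty\,\|\varphi_{f_t(z),f_t(w)}\|
\le\frac{2\kappa}{1-t^2\kappa^2}\,\Lambda(t).$$
Integrating, we find
$$\left|\log\frac{\Lambda(1)}{\Lambda(0)}\right|
\le\log\frac{1+\kappa}{1-\kappa}=\log K .$$
In other words,
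$$\frac1K\log\frac{16}{|z-w|}\le\log\frac{16}{|f(z)-f(w)|}
\le K\log\frac{16}{|z-w|},$$
which is \eqref{mori}.

The sharpness is classical (\cite{Mori}, \cite[p.~68]{LV}). We recall an
example, since it is needed in Corollary~\ref{surf}. For $0<\alpha<\pi$
regard the upper half $\mathbf U^+$ of the disk as a quadrilateral with
vertices $-1,0,1,e^{i\alpha}$. The function $(2-\zeta-1/\zeta)/4$ maps
it conformally onto the upper half-plane with vertices $1,\infty,0,k^2$,
where $k=\sin(\alpha/2)$. So it is conformally equivalent to a rectangle
whose sides have the ratio
$$R(\alpha)=\frac{\mathcal K(\sqrt{1-k^2})}{\mathcal K(k)},$$
where $\mathcal K$ is the complete elliptic integral of the first kind.
The function $R$ decreases continuously from $\infty$ to $0$, and
\begin{equation}\label{asym}
\frac\pi2R(\alpha)=\log\frac4k+o(1)=\log\frac{16}{2\sin\alpha}+o(1),
\qquad\alpha\to0 .
\end{equation}
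Define $\beta$ by $R(\beta)=R(\alpha)/K$. Then $\beta\to0$ as
$\alpha\to0$. The affine mapping between the two rectangles induces a
$K$-quasiconformal self-mapping of $\mathbf U^+$ which fixes $-1,0,1$
and takes $e^{i\alpha}$ to $e^{i\beta}$. Reflection in the real axis
gives $F_\alpha\in\mathcal Q_K$ with
$F_\alpha(e^{\pm i\alpha})=e^{\pm i\beta}$. By \eqref{asym},
\begin{equation}\label{sharp}
\lim_{\alpha\to0}
\frac{|F_\alpha(e^{i\alpha})-F_\alpha(e^{-i\alpha})|}
{|e^{i\alpha}-e^{-i\alpha}|^{1/K}}
=\lim_{\alpha\to0}\frac{2\sin\beta}{(2\sin\alpha)^{1/K}}=16^{1-1/K}.
\end{equation}
Thus the upper constant in \eqref{mori} is best possible. The mappings
$F_\alpha^{-1}$ show the same for the lower constant.
\end{proof}

Let $\tau:\overline{\mathbf U}\to\mathbf R^n$, $n\ge2$, be a nonconstant
mapping of class $\mathscr C^1(\overline{\mathbf U})$ which is harmonic
in $\mathbf U$ and satisfies $|\tau_x|=|\tau_y|$ and
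$\langle\tau_x,\tau_y\rangle=0$. Thus $\tau$ gives isothermal
coordinates on a disk-type minimal surface. Smoothness up to
$\mathbf T$ is automatic if the surface spans a Jordan curve with
H\"older continuous tangent (see \cite{Ni}, \cite{Wa}). For such curves
and normalized $\tau$, an explicit bound for $\max|\tau_x|$ in terms of
the curve is given in \cite{Ka}.

\begin{corollary}\label{surf}
Let $\tau$ be as above. The least constant $H$ such that
$$|u(z)-u(w)|\le H|z-w|^{1/K},\qquad z,w\in\overline{\mathbf U},$$
for all $K$-quasiconformal parametrizations $u=\tau\circ f$,
$f\in\mathcal Q_K$, is
$$H=16^{1-1/K}\max_{\overline{\mathbf U}}|\tau_x| .$$
In particular, for $K$-quasiconformal mappings of $\mathbf U$ onto
itself which take $0$ to a given point $p$, the least constant is
$16^{1-1/K}(1+|p|)/(1-|p|)$.
\end{corollary}

\begin{proof}
By conformality the operator norm of $\nabla\tau$ equals $|\tau_x|$. So
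$\tau$ is Lipschitz with constant $\max|\tau_x|$, and
Theorem~\ref{thm} shows that the stated $H$ is admissible.

The function $|\tau_x|$ is subharmonic, so it attains its maximum at
some $\eta\in\mathbf T$. We have
$$\lim_{\beta\to0}
\frac{|\tau(\eta e^{i\beta})-\tau(\eta e^{-i\beta})|}{2\sin\beta}
=|\tau_x(\eta)| .$$
In view of \eqref{sharp}, the mappings $u=\tau\circ(\eta F_\alpha)$ show
that no smaller constant is admissible. For the last statement take
$\tau(z)=(z+p)/(1+\bar pz)$.
\end{proof}

\subsection{Remarks}
Lemma~\ref{key} is in fact equivalent to \eqref{mori}. To see this, take
the symmetric $\mu$ which equals
$-\kappa\,\overline{\varphi_{a,b}}/|\varphi_{a,b}|$ in $\mathbf U$,
apply \eqref{mori} to $f_t$ at the points $a,b$, and differentiate at
$t=0$ by means of Lemma~\ref{chord}.

Theorem~\ref{thm} does not determine the largest value of $|f(z)-f(w)|$
for a prescribed value of $|z-w|$. One may ask whether this value is
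always attained with $z,w\in\mathbf T$; our estimates do not decide
this. The analogue of $M(K)$ for the unit ball of $\mathbf R^n$,
$n\ge3$, studied in \cite{AV}, \cite{FV} and \cite{BV}, is also outside
the reach of the present method, which depends on the solvability of the
Beltrami equation.

\end{document}
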